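\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\fre}{\mathfrak{e}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\sfL}{\mathsf{L}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\Jc}{J_{\mathrm c}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\title[The wetting transition for a Potts interface]{The wetting transition for a Potts interface\\ along an attractive wall}
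\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the interface of the planar Potts model, at any temperature below the critical one, along a wall that carries a boundary field. There is a critical field, strictly between zero and the bulk coupling. Above it, the rescaled interface converges to the Brownian excursion. At the critical field, it converges to the reflected Brownian bridge. Below it, the interface stays within logarithmic distance of the wall. We also find the sharp asymptotics of the partition function in each regime, the order of the transition, and the scaling limits in the critical window.
\end{abstract}

\maketitle

\section{Introduction and results}

Below the critical temperature, a planar Ising or Potts interface that is kept away from the boundary scales to a Brownian bridge~\cite{GI,CIV}. Along a wall, it loses entropy and may gain energy. The competition between these two effects produces the wetting transition.

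The case in which the wall offers no reward is now understood. Following low-temperature work such as~\cite{IST}, Ioffe, Ott, Velenik and Wachtel~\cite{IOVW} proved that the Potts interface then converges to the Brownian excursion, at every subcritical temperature. Limits of the same repulsive type have since been obtained for Ising polymers~\cite{CKL}, for several non-intersecting interfaces~\cite{DAl}, and for the disordered layer at a discontinuous transition~\cite{DGO}.

Less is known when the wall attracts the interface. For the Ising model, Abraham~\cite{Abr} computed the critical field exactly, and Fr\"ohlich and Pfister~\cite{FP} developed the thermodynamics of the transition. The scaling limits are known for effective random-walk models~\cite{IY,DGZ,CGZ,Soh}. For the Ising interface itself, they appear as an open problem in~\cite[Section~4.5]{BIV}. Ioffe and Velenik~\cite[Section~2.1]{IV} conjecture a Brownian excursion above the critical field and the modulus of a Brownian bridge at the critical field. The wetting problem for the Potts model is raised by Ott and Velenik~\cite[Section~1.3]{OV}, who treat pinning by a defect line in the bulk. To our knowledge, for general $q$ it was not even known that the interface can escape from a wall which rewards it.

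In this paper we determine the whole wetting diagram, for every $q$ and every subcritical temperature. In particular, we extend the theorem of~\cite{IOVW} to its optimal range and prove both conjectures of~\cite{IV}. The argument of~\cite{IOVW} dominates the system by the bulk measure, which is impossible for an attractive wall. We construct instead a renewal structure for the measure with the wall, valid for every strength of the attraction. It leaves only three possible behaviours, and strict monotonicity then shows that the intermediate one occurs at exactly one point.

\subsection{Notations and Conventions}
The letters $C,c$ denote positive constants that may change from line to line. Vertices of $\Z^2$ are written $u=(u_1,u_2)$, and $u_2$ is the \emph{height} of $u$. The open cluster of $u$ is $\cC_u$. We write $\fre$ for the normalized Brownian excursion and $\frb$ for the standard Brownian bridge on $[0,1]$. The local time (occupation density) of $\frb$ at $0$ is $\sfL$.

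\subsection{The Random-Cluster Model with a Wall}
Let $q\ge1$ be real. On a finite graph with edge weights $x_e\ge0$, the free random-cluster measure gives to a set $\omega$ of open edges a probability proportional to $q^{\#\{\text{clusters}\}}\prod_{e\in\omega}x_e$. We use without comment the FKG inequality, monotonicity in the weights and in the boundary condition, the domain Markov property and finite energy~\cite{Gri}.

Fix $0<\beta<\beta_{\mathrm c}(q)=\log(1+\sqrt q)$ and $0\le J'<1$. Let $\cL$ be the set of edges with both endpoints at height $0$. For $J>0$, set
\[
x_e=\begin{cases}e^{\beta J}-1&\text{if }e\in\cL,\\ e^{\beta J'}-1&\text{if $e$ has an endpoint of negative height},\\ e^\beta-1&\text{otherwise.}\end{cases}
\]
The hard wall is $J'=0$. Let $\Phi_{J,\Lambda}$ be the free measure on $\Lambda=\{-N,\dots,N\}^2$, and let $\Phi_J$ be its limit as $N\to\infty$. Put $v_L=(-N,0)$, $v_R=(N,0)$ and
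\[
Z_N(J)=\Phi_{J,\Lambda}(v_L\lra v_R).
\]
Let $\Gamma$ be the cluster of $v_L$ under $\Phi_{J,\Lambda}(\,\cdot\mid v_L\lra v_R)$, and let $\Gamma^+_k$ and $\Gamma^-_k$ be its largest and smallest heights in column $k$. After linear interpolation, set\footnote{In~\cite{IOVW} the heights are divided by $\sqrt N$. Since the endpoints are at distance $2N$, the normalization that makes the curvature $\chi$ appear in the limit is $\sqrt{2N}$.}
\[
\hat\Gamma^\pm(t)=\frac1{\sqrt{2N}}\,\Gamma^\pm_{-N+2Nt},\qquad t\in[0,1].
\]

\subsection{Surface Tension and Wall Free Energy}
Let $\Phi^+$ be the homogeneous measure on $\Z^2$ with weights $e^\beta-1$. Its inverse correlation length $\tau(x)=-\lim\frac1n\log\Phi^+(0\lra\lfloor nx\rfloor)$ is a norm, namely the surface tension of the dual model. Write $\tau=\tau(1,0)$. Let $\chi$ be the curvature at $(\tau,0)$ of the Wulff shape $\mathbf K=\{t: t\cdot x\le\tau(x)\text{ for all }x\}$. The wall free energy and the wetting point are
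\[
\xi(J)=-\lim_{n\to\infty}\frac1n\log\Phi_J\bigl(0\lra(n,0)\bigr),\qquad \Jc=\sup\{J:\xi(J)=\tau\}.
\]

\subsection{Results}
Weak convergence is understood in $C[0,1]$, as $N\to\infty$.

\begin{theorem}\label{thm:main}
Let $q\ge1$, $0<\beta<\beta_{\mathrm c}(q)$ and $0\le J'<1$. Then $1<\Jc<\infty$. For each $J>0$ there are $A_J,C\in(0,\infty)$ such that $\max_k(\Gamma_k^+-\Gamma_k^-)\le C\log N$ with probability tending to one, and the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $J<\Jc$, then $Z_N(J)\sim A_JN^{-3/2}e^{-2\tau N}$ and $\hat\Gamma^+\Rightarrow\sqrt\chi\,\fre$.
\item If $J=\Jc$, then $Z_N(J)\sim A_JN^{-1/2}e^{-2\tau N}$ and $\hat\Gamma^+\Rightarrow\sqrt\chi\,|\frb|$.
\item If $J>\Jc$, then $\xi(J)<\tau$, $Z_N(J)\sim A_Je^{-2\xi(J)N}$, and $\max_k|\Gamma^\pm_k|\le C\log N$ with probability tending to one.
\end{enumerate}
\end{theorem}

For $J\le1$, the convergence in (i) is \cite[Theorems~1.1 and~1.2]{IOVW}, and the asymptotics of $Z_N$ were announced in \cite[Theorem~1.4]{IOVW}. Our second result describes the passage between the three regimes.

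\begin{theorem}\label{thm:window}
In the same setting, there is $\kappa\in(0,\infty)$ such that
\begin{equation}\label{eq:order}
\tau-\xi(J)\sim\tfrac12\kappa^2(J-\Jc)^2\qquad\text{as }J\downarrow\Jc .
\end{equation}
If $J=\Jc+s/\sqrt{2N}$ with $s\in\mathbb R$ fixed, then $Z_N(J)/Z_N(\Jc)\to\bE e^{\kappa s\sfL}$, and $\hat\Gamma^+$ converges weakly to the law of $\sqrt\chi\,|\frb|$ under the measure with density $e^{\kappa s\sfL}/\bE e^{\kappa s\sfL}$.
\end{theorem}

\subsection{The Potts Interface}
Let $q\ge2$ be an integer and $J'=0$. Put Potts spins on the faces of $\{-N,\dots,N\}\times\{0,\dots,N\}$, with boundary colour $1$ below the box and colour $2$ on the other three sides. Take coupling $h\beta^*$ across the bottom side and $\beta^*>\beta_{\mathrm c}(q)$ elsewhere. Define $\beta$ and $J$ by
\[
(e^\beta-1)(e^{\beta^*}-1)=q=(e^{\beta J}-1)(e^{h\beta^*}-1).
\]
The Edwards--Sokal coupling and duality, as in \cite[Section~1.3]{IOVW}, realize the Peierls contour joining $v_L$ to $v_R$ as a connected subset of $\Gamma$. The map $h\mapsto J$ is a decreasing bijection of $(0,\infty)$ that fixes $1$. Hence:

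\begin{corollary}
For every $\beta^*>\beta_{\mathrm c}(q)$ there is $h_{\mathrm w}\in(0,1)$ such that the rescaled Potts interface converges to $\sqrt\chi\,\fre$ if $h>h_{\mathrm w}$ and to $\sqrt\chi\,|\frb|$ if $h=h_{\mathrm w}$. If $0<h<h_{\mathrm w}$, its height is $O(\log N)$ with probability tending to one.
\end{corollary}

\subsection{Organization of the Paper}
Section~\ref{sec:cones} shows that a long cluster has a positive density of cone-points for every $J$. It adapts the coarse-graining of~\cite{CI,CIV}. Section~\ref{sec:walk} turns the cluster into a Markov random walk whose kernel is close to the bulk kernel away from the wall. The randomized renewal times used there come from~\cite{CFF,OV}; see also~\cite{AOV}. Section~\ref{sec:exc} reduces this walk to a scalar renewal process of excursions. The theorems are proved in Section~\ref{sec:proofs}, where we follow the renewal approach to effective models of~\cite{DGZ,CGZ,Soh}. Estimates on random walks and renewal processes are collected in Section~\ref{sec:fluct}. The appendix recalls the coupling inequality of~\cite{IOVW}.

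\section{Mixing and Cone-Points}\label{sec:cones}

From now on $J$ ranges over an arbitrary compact subinterval of $(0,\infty)$, and constants are uniform over it. Let $\Y=\{0,1,\dots\}$ if $J'=0$ and $\Y=\Z$ otherwise. For $\Phi_J$, all vertices, edges and boxes are taken in the graph $\Z\times\Y$, on which the weights are bounded away from $0$ and $\infty$. If $J'>0$, let $\Phi^-$ be the homogeneous measure with weights $e^{\beta J'}-1$. If $J'=0$, all statements about $\Phi^-$ are to be ignored. The letter $\Phi$ stands for any of $\Phi_J,\Phi^+,\Phi^-$, and $\xi$ for its horizontal decay rate.

\subsection{Basic Estimates}
Under the wired measure in the box of radius $r$ centred at any vertex $v$,
\begin{equation}\label{eq:wired}
v\text{ is connected to the boundary of the box with probability at most }Ce^{-cr}.
\end{equation}
By monotonicity it suffices to check this when $J'=1$ and $J\ge1$. For homogeneous weights it is the sharpness of the phase transition~\cite{BD,DRT}. For $v$ at height $0$ it is proved in \cite[Lemma~3.1 and the remark following it]{OV}. For general $v$, use the first fact if $|v_2|>\epsilon r$. Otherwise, join $v$ to height $0$ at cost $e^{-C\epsilon r}$ and use the second, with $\epsilon$ small.

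The monotone coupling of the free and wired measures in a box turns~\eqref{eq:wired} into the following property.
\begin{itemize}
\item[(M)] If two of our weight families, possibly with some edges deleted, agree within distance $r$ of an edge $e$, then the probabilities that $e$ is closed differ by at most $Ce^{-cr}$. By finite energy, so do their logarithms.
\end{itemize}
For a set of edges $D$, we write $\Phi(\cdot\mid D)$ for the measure with the edges of $D$ deleted, that is, conditioned to be closed. Put $\phi(A\mid D)=\Phi(\text{all edges of $A$ are closed}\mid D)$ and $\phi(A)=\phi(A\mid\varnothing)$. Closing the edges of a finite set $A$ one at a time gives, for $D\subset D'$,
\begin{equation}\label{eq:mix}
0\le\log\frac{\phi(A\mid D')}{\phi(A\mid D)}\le C\sum_{e\in A}e^{-c\,d(e,D'\setminus D)}.
\end{equation}
Let $\gamma\ni u$ be a finite connected graph using no edge of $D$, and let $\bar E(\gamma)$ be the set of edges incident to its vertices. Comparison with the configuration in which these vertices are isolated gives
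\begin{equation}\label{eq:cluster}
\Phi(\cC_u=\gamma\mid D)=w(\gamma)\,\phi(\bar E(\gamma)\mid D),\qquad w(\gamma)=q^{1-|V(\gamma)|}\prod_{e\in\gamma}x_e .
\end{equation}

Given $n$, let $D_L$ be the set of edges with an endpoint to the left of column $0$, and $D_R$ the set of edges with an endpoint to the right of column $n$. The \emph{strip measure} is $\Phi^{[n]}=\Phi(\cdot\mid D_L\cup D_R)$.

\begin{lemma}\label{lem:xi}
We have $\Phi(u\lra v)\le e^{-\xi|u_1-v_1|}$ and $\Phi^{[n]}(0\lra(n,0))=e^{-\xi n+o(n)}$. The function $\xi(J)$ is positive, continuous and nonincreasing. It equals $\tau$ for $J\le1$ and tends to $0$ as $J\to\infty$.
\end{lemma}

\begin{proof}
By FKG, $\Phi(u\lra u+(n,0))$ is supermultiplicative in $n$. Its rate does not depend on $u$, by finite energy, so it is at most $e^{-\xi n}$. Reflecting $u$ in the column of $v$ and using FKG gives the first bound.

For a lower bound in the strip, concatenate about $n/m$ connections of length $m$, each realized inside a box of radius $r$, and add straight paths of bounded length at both ends. By FKG, the resulting rate is at most $-\frac1m\log$ of the probability of one such connection under the free measure of its box. Let $r\to\infty$ and then $m\to\infty$. The same construction at height $r+1$ shows that $\xi(J)\le\tau$, and monotonicity gives equality for $J\le1$.

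The strip contains $n$ edges of $\cL$. Hence $|\partial_J\log\Phi_J^{[n]}(0\lra(n,0))|\le Cn$, and $\xi$ is continuous. Positivity follows from~\eqref{eq:wired}. Opening these $n$ edges shows that $\xi(J)\to0$.
\end{proof}

In particular, $1\le\Jc<\infty$ and $\xi(\Jc)=\tau$.

\subsection{Density of Cone-Points}
By~\eqref{eq:wired}, we can fix an integer $b\ge1$ such that $\Phi(u\lra v)\le Ce^{-\tau|u_2-v_2|/b}$. Set
\[
a=4b,\qquad\cY=\{x:|x_2|\le ax_1\}.
\]
A vertex $z$ of a connected graph $\gamma$ is a \emph{cone-point} if $V(\gamma)\subset(z+\cY)\cup(z-\cY)$. It is then the only vertex of $\gamma$ in its column. The point of the next statement is that the exponent is measured against $\xi(J)$, whatever the value of $J$.

\begin{proposition}\label{prop:cones}
Let $\Phi$ be $\Phi_J$ or $\Phi^+$. There is $\rho>0$ such that the following holds. Let $n=v_1-u_1\ge0$, and let every edge of $D$ have an endpoint outside the columns $u_1,\dots,v_1$. Then
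\[
\Phi\bigl(u\lra v,\ \cC_u\text{ has fewer than $\rho n$ cone-points}\bigm|D\bigr)\le Ce^{-(\xi+c)n}.
\]
\end{proposition}

\begin{proof}
We may assume that $n$ is large. Put $\|x\|=\max(|x_1|,|x_2|/b)$, so that $\Phi(x\lra y)\le Ce^{-\xi\|x-y\|}$. Let $B_K(x)$ be the ball of radius $K$ for this norm. Fix a large integer $K$, and let $r=\lceil\sqrt K\rceil$ and $K'=K+r+1$.

\emph{Step 1: the skeleton.} Put $y_0=u$. Given $y_0,\dots,y_i$, let $A_i=\bigcup_{j\le i}B_{K+r}(y_j)$. A \emph{candidate for $j$} is a vertex $y\in\cC_u\setminus A_i$, adjacent to $B_{K+r}(y_j)$, that is joined inside $B_K(y)\setminus A_i$ to a vertex at $\|\cdot\|$-distance $K$ from $y$. Take the least $j\le i$ that has a candidate. Let $y_{i+1}$ be its first candidate in some fixed order, and call $y_j$ the parent of $y_{i+1}$. Stop when there is no candidate.

This produces a tree with $M$ edges, each of $\|\cdot\|$-length at most $K'$. Every vertex of $\cC_u$ is within $\|\cdot\|$-distance $2K'$ of some $y_i$: consider the last exit from $A_M$ of an open path leading to it. Since $A_i$ increases, the indices of the parents are nondecreasing. There are therefore at most $(CK^2)^{M_0}$ possible sequences $y_1,\dots,y_{M_0}$.

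Fix such a sequence. Let $U=B_K(y_i)\setminus A_{i-1}$, and let $G_i$ be the connection event in $U$ required of $y_i$. The events $G_1,\dots,G_{i-1}$ involve no vertex of the $\ell^\infty$-neighbourhood $U^r$ of radius $r$ of $U$. Hence $\Phi(G_i\mid D;G_1,\dots,G_{i-1})$ is at most the probability of $G_i$ under the wired measure on $U^r$. Under the latter, given the edges of $U$, the set $U$ is connected to the boundary of $U^r$ with probability at most $CK^2e^{-cr}\le\frac12$. This follows by applying~\eqref{eq:wired} to the vertices at distance $\lfloor r/2\rfloor$ from $U$. When there is no such connection, exploring the cluster of the boundary leaves free boundary conditions around $U$. Therefore
\[
\Phi(G_i\mid D;G_1,\dots,G_{i-1})\le2\Phi(G_i)\le CKe^{-\xi K},
\]
and $\Phi(M\ge M_0\mid D)\le(CK^3e^{-\xi K})^{M_0}$. For $K$ large, which we now fix, we get
\[
\Phi(M\ge1.01\,n/K'\mid D)\le e^{-1.005\,\xi n}.
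\]

\emph{Step 2: approximate cone-points.} Suppose that $u\lra v$ and $M<1.01\,n/K'$. Choose a vertex of the tree within distance $2K'$ of $v$. It is at least $n/K'-2$ tree edges away from $u$. Walk from $u$ to this vertex, crossing the edges between them once and all other tree edges twice. This gives a sequence $z_0,\dots,z_m$ that visits the whole tree, with $n/K'-2\le m\le1.02\,n/K'+2$. The numbers $d_i=K'-(z_i-z_{i-1})_1$ are nonnegative, and their sum is at most $0.02\,n+4K'$.

Call $i$ \emph{bad} if, for some $j\ne i$, the sum of the $d$'s over the steps between $i$ and $j$ exceeds $K'|i-j|/2$. The bad indices with a witness $j>i$ can be covered greedily, from the left, by disjoint intervals $[i,j)$ of this type. Their number is thus at most $2\sum d_i/K'$, and the same holds for $j<i$. So at least $n/(2K')$ indices are not bad. For such an index $i$ and every $j$,
\[
\operatorname{sgn}(j-i)\,(z_j-z_i)_1\ge K'|j-i|/2,\qquad|(z_j-z_i)_2|\le bK'|j-i|.
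\]
Put $R=6K'$. With $z=z_i$, it follows that $|x_2-z_2|\le2b|x_1-z_1|+bR$ for every $x\in\cC_u$. Select a set $\mathcal Z$ of at least $c_1n$ such points, whose columns lie between $u_1$ and $v_1$ and are at distance at least $4R$ from each other and from $u_1$ and $v_1$. For $z,z'\in\mathcal Z$ and $x\in\cC_u$,
\begin{equation}\label{eq:approx}
|x_2-z_2|\le3b\max(R,|x_1-z_1|),\qquad|z'_2-z_2|\le2b|z'_1-z_1|.
\end{equation}

\emph{Step 3: surgery.} Let $\gamma$ be a cluster as in Step 2 with fewer than $\rho n$ cone-points. Let $k=\lceil\rho n\rceil$, and choose any $k$ points of $\mathcal Z$. For each chosen $z$, put
\[
\Delta(z)=\{x:|x_1-z_1|<R,\ |x_2-z_2|\le3bR\}.
\]
Delete the vertices of $\gamma$ in $\Delta(z)$. Add the two extreme columns of $\Delta(z)$, the row of $z$ in $\Delta(z)$, and the horizontal edges joining $\Delta(z)$ to the vertices of $\gamma$ in the columns $z_1\pm R$.

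The resulting graph $\gamma'$ is connected and contains $u$ and $v$. By~\eqref{eq:approx} and $a=4b$, every chosen point is a cone-point of $\gamma'$. Conversely, let $x$ be a cone-point of $\gamma'$ outside the modified boxes. Its double cone contains the nearer extreme column of each modified box, hence the whole box. So $x$ was a cone-point of $\gamma$. It follows that $\gamma'$ has at most $(2R+1)k$ cone-points.

Given $\gamma'$, there are thus at most $2^{(2R+1)k}$ possibilities for the chosen points, and then at most $e^{Ck}$ possibilities for $\gamma$. By~\eqref{eq:cluster} and finite energy, the probabilities of $\gamma$ and $\gamma'$ differ by a factor at most $e^{Ck}$. These constants do not depend on $\rho$. The total probability of the clusters $\gamma$ under consideration is therefore at most
\[
e^{Ck}\binom{\lceil c_1n\rceil}{k}^{-1}\Phi(u\lra v)\le\Bigl(\frac{e^Ck}{c_1n}\Bigr)^ke^{-\xi n}.
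\]
For small $\rho$, this is at most $e^{-k-\xi n}$.
\end{proof}

\section{The Effective Random Walk}\label{sec:walk}

\subsection{Diamond Decomposition and Renewal}
A \emph{piece} from $u$ to $v$, of length $t=v_1-u_1\ge1$, is a connected graph that contains $u$ and $v$ and lies in $(u+\cY)\cap(v-\cY)$. Let $E(\gamma)$ be the set of edges of $\bar E(\gamma)$ whose leftmost abscissa belongs to $[u_1,v_1)$. Put $W(\gamma)=w(\gamma)\phi(E(\gamma))$. At most four edges of $\bar E(\gamma)$ are missing from $E(\gamma)$, so
\begin{equation}\label{eq:Wbound}
W(\gamma)\le C\Phi(\cC_u=\gamma),\qquad\sum_{\gamma:u\to v}W(\gamma)\le Ce^{-\xi t}.
\end{equation}

Let $u=z_0,\dots,z_m=v$ be the cone-points of $\gamma$, from left to right. They split $\gamma$ into pieces $\gamma_1\circ\dots\circ\gamma_m$. The weight $w$ is multiplicative under this splitting, and the sets $E_k=E(\gamma_k)$ partition $E(\gamma)$. Define
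\[
p_k(j)=\phi(E_k\mid E_{k-1}\cup\dots\cup E_{k-j}),\qquad0\le j\le k-1,
\]
so that $W(\gamma)=w(\gamma)\prod_kp_k(k-1)$. The sequence $p_k(j)$ is nondecreasing in $j$. Hence we can introduce independent \emph{ranges} $r_1,\dots,r_m$ with
\[
\bP(r_k\le j)=p_k(j)/p_k(k-1).
\]
The set $E_k$ has at most $C(i+1)$ edges at horizontal distance $i$ from $z_{k-1}$, and these are at distance at least $i+j-1$ from $E_1\cup\dots\cup E_{k-j-1}$. So~\eqref{eq:mix} gives
\begin{equation}\label{eq:range}
\bP(r_k\le j)\ge\exp(-Ce^{-cj}),\qquad j\ge0 .
\end{equation}
We say that $r_k$ \emph{covers} $z_{k-r_k},\dots,z_{k-1}$, and we define
\[
Q(\gamma)=W(\gamma)\,\bP(z_1,\dots,z_{m-1}\text{ are all covered}).
\]
Write each $p_k(k-1)$ as the sum of the increments $p_k(j)-p_k(j-1)$, with $p_k(-1)=0$. The $j$th increment depends only on $\gamma_{k-j},\dots,\gamma_k$. Cutting at the uncovered cone-points therefore gives the exact identity
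\begin{equation}\label{eq:renewal}
W(\gamma)=\sum_{\gamma=\lambda_1\circ\dots\circ\lambda_M}Q(\lambda_1)\cdots Q(\lambda_M),
\end{equation}
where the sum runs over all decompositions of $\gamma$ into pieces.

To treat the sides of the strip we shall need two more independent ranges satisfying~\eqref{eq:range}. The range $r_L$ covers the first $r_L$ of the points $z_0,\dots,z_m$, and $r_R$ covers the last $r_R$ of them.

\begin{lemma}\label{lem:cover}
With or without $r_L$ and $r_R$, the probability that $z_1,\dots,z_{m-1}$ are all covered is at most $Ce^{-cm}$. The same holds conditionally on $r_k=j$, for any $k$ and any $j\le m/4$.
\end{lemma}

\begin{proof}
Call a range \emph{long} if it exceeds $j_0$, if it is $r_L$ or $r_R$, or if it is the one conditioned on. For $j_0$ large, \eqref{eq:range} and the exponential Chebyshev inequality show that the long ranges have sum at most $m/2$, except with probability $Ce^{-cm}$. Condition on the long ranges. The others are independent and at most $j_0$, and each vanishes with probability at least $e^{-C}$. For $m$ large, we can choose $cm$ points $z_i$, with indices at least $j_0$ apart, that no long range covers. Such a point is uncovered if the ranges among $r_{i+1},\dots,r_{i+j_0}$ that are not long vanish. These events are independent, and each has probability at least $e^{-Cj_0}$.
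\end{proof}

\subsection{Clusters in the Strip}
Let $\Phi$ be $\Phi_J$ or $\Phi^+$, and let $v_1=n$. Consider a connected graph $\gamma\ni0,v$ in the strip, with cone-points $z_0,\dots,z_m$. It splits as $\gamma_0\circ\gamma_1\circ\dots\circ\gamma_{m+1}$. Let $E_1,\dots,E_m$ be as before, with union $B$. Let $E_0$ and $E_{m+1}$ be the remaining edges of $\bar E(\gamma)$ in the strip, on the left and on the right respectively. For $0\le j\le m$, set
\[
\Psi_L(j)=\frac{\phi(E_1\cup\dots\cup E_j\mid E_0\cup D_L)}{\phi(E_1\cup\dots\cup E_j)}.
\]
Define $\Psi_R(j)$ in the same way, using the last $j$ of the sets $E_1,\dots,E_m$ and conditioning on $E_{m+1}\cup D_R$. By the chain rule and~\eqref{eq:mix}, $0\le\log(\Psi_L(j)/\Psi_L(j-1))\le Ce^{-cj}$, and likewise for $\Psi_R$. So the ranges defined by $\bP(r_L\le j)=\Psi_L(j)/\Psi_L(m)$ and $\bP(r_R\le j)=\Psi_R(j)/\Psi_R(m)$ satisfy~\eqref{eq:range}.

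A \emph{left end} from $0$ to $z$ is a connected graph $\lambda\ni0,z$ contained in $\{x_1\ge0\}\cap(z-\cY)$. It splits as $\gamma_0\circ\dots\circ\gamma_m$ with $z_m=z$, and we put
\[
\rho_L(\lambda)=w(\lambda)\,\phi(E_0\cup B\mid D_L)\,\bP(r_L,r_1,\dots,r_m\text{ cover }z_0,\dots,z_{m-1}).
\]
A \emph{right end} from $z$ to $v$ is a connected graph $\lambda\ni z,v$ contained in $\{x_1\le n\}\cap(z+\cY)$. It splits as $\gamma_1\circ\dots\circ\gamma_{m+1}$ with $z_0=z$, and we put
\[
\rho_R(\lambda)=w(\lambda)\,\phi(B\cup E_{m+1}\mid D_R)\,\bP(r_1,\dots,r_m,r_R\text{ cover }z_1,\dots,z_m).
\]
Ends may have length $0$.

\begin{proposition}\label{prop:rep}
For given endpoints at horizontal distance $t$, each of the sums $\sum Q(\lambda)$, $\sum\rho_L(\lambda)$ and $\sum\rho_R(\lambda)$ is at most $Ce^{-(\xi+c)t}$. Moreover, uniformly in $v$ with $v_1=n$,
\[
\sum_{\gamma\ni0,v}\Bigl|\Phi^{[n]}(\cC_0=\gamma)-\!\!\sum_{\gamma=\lambda_L\circ\lambda_1\circ\dots\circ\lambda_M\circ\lambda_R}\!\!\rho_L(\lambda_L)\prod_{i=1}^MQ(\lambda_i)\,\rho_R(\lambda_R)\Bigr|\le Ce^{-(\xi+c)n}.
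\]
\end{proposition}

\begin{proof}
By~\eqref{eq:cluster} and Lemma~\ref{lem:cover}, each of the three weights is at most $Ce^{-cm}$ times the probability that $\lambda$ is a cluster under $\Phi(\cdot\mid D)$, with $D=\varnothing$, $D_L$ or $D_R$. The first claim follows from Proposition~\ref{prop:cones} and Lemma~\ref{lem:xi}.

For $\gamma$ with at least one cone-point, put
\[
\widetilde W(\gamma)=w(\gamma)\,\phi(E_0\mid D_L)\,\phi(E_{m+1}\mid D_R)\,\Psi_L(m)\Psi_R(m)\,\phi(B).
\]
Expand $\Psi_L(m)$, $\Psi_R(m)$ and the factors $p_k(k-1)$ of $\phi(B)$ into increments, as in~\eqref{eq:renewal}. This shows that the inner sum in the statement equals $\widetilde W(\gamma)\,\bP(\text{some }z_i\text{ is uncovered})$. On the other hand, with $F_L=E_0\cup D_L$ and $F_R=E_{m+1}\cup D_R$,
\[
\Phi^{[n]}(\cC_0=\gamma)=w(\gamma)\,\phi(E_0\mid D_L\cup F_R)\,\phi(E_{m+1}\mid D_L\cup D_R)\,\phi(B\mid F_L\cup F_R).
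\]
Monotonicity and $\Psi_R\le C$ give $\widetilde W(\gamma)\le C\Phi^{[n]}(\cC_0=\gamma)$. By Proposition~\ref{prop:cones}, we may therefore discard the graphs with fewer than $\rho n$ cone-points.

The remaining graphs have at most $Cn^2$ edges, and $d(F_L,F_R)\ge\rho n-2$. By~\eqref{eq:mix}, the factors involving $E_0$ and $E_{m+1}$ in the two displays agree up to $1+O(e^{-cn})$. Each edge of $B$ is at distance at least $\rho n/3$ from $F_L$ or from $F_R$. Closing these edges one at a time and using (M), we get
\[
\phi(B\mid F_L\cup F_R)\,\phi(B)=\phi(B\mid F_L)\,\phi(B\mid F_R)\,(1+O(e^{-cn})).
\]
Hence $\widetilde W(\gamma)=\Phi^{[n]}(\cC_0=\gamma)(1+O(e^{-cn}))$. Lemma~\ref{lem:cover} completes the proof.
\end{proof}

\subsection{The Kernel}
We use two normalizations. Either $\sigma=\xi(J)$, or $\sigma=\tau$ and $\tau-\xi(J)\le c_0$, where $c_0$ is half of the constant $c$ in Proposition~\ref{prop:rep}. For the measure $\Phi_J$, set
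\[
k(y,y';t)=e^{\sigma t}\sum_{\gamma:(0,y)\to(t,y')}Q(\gamma).
\]
Define $k(\ini,y;t)$ in the same way from $\rho_L$ and the left ends from $0$ to $(t,y)$. Define $k(y,\out;t)$ from $\rho_R$ and the right ends from $(n-t,y)$ to $(n,0)$; it does not depend on $n$. For $\Phi^\pm$ the kernel is translation invariant, and we denote it by $p^\pm(y'-y;t)$.

All these kernels vanish unless the vertical displacement is at most $at$. A piece without interior cone-points has $Q=W>0$. Examples are a horizontal edge, a ladder of height one with a horizontal edge attached at each end, and a three-edge staircase. Therefore
\begin{equation}\label{eq:pos}
k(y,y;t)>0\quad(t\ge1),\qquad k(y,y';2)>0\quad(|y-y'|=1),
\end{equation}
for all heights in $\Y$, and the same holds for $p^\pm$.

\begin{lemma}\label{lem:bulk}
Let $\sigma=\tau$. Then $p^+$ is the law of a step $(\theta,\zeta)$ that is symmetric in $\zeta$, has exponential tails, and satisfies $\operatorname{Var}(\zeta)/\bE\theta=\chi$. The kernel $p^-$ has exponential tails and total mass less than $1$.
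\end{lemma}

\begin{proof}
Symmetry is clear, and the tails of $p^+$ come from Proposition~\ref{prop:rep}. Let
\[
\mathbf G(r,h)=\sum_{\zeta,t}p^+(\zeta;t)e^{-rt+h\zeta},\qquad r(h)=\max_s\bigl(\tau+hs-\tau(1,s)\bigr).
\]
For small $h$, the point $(\tau-r(h),h)$ lies on $\partial\mathbf K$. Consider the series
\[
\sum_{n,y}e^{(\tau-r)n+hy}\,(\Phi^+)^{[n]}\bigl(0\lra(n,y)\bigr).
\]
It converges for $r>r(h)$. It diverges for $r<r(h)$, by the concatenation argument of Lemma~\ref{lem:xi} in the direction $(1,s)$. For small $r$ and $h$, the terms with $|y|>an$ are summable by the choice of $b$. So, by Proposition~\ref{prop:rep}, the series converges exactly when $\mathbf G(r,h)<1$. Thus $\mathbf G(r(h),h)=1$. Taking $h=0$ shows that $p^+$ has mass $1$. Expanding to second order gives $r(h)\sim h^2\operatorname{Var}(\zeta)/(2\bE\theta)$, which identifies the curvature.

The edge going right from a cone-point in a column $0,\dots,n-1$ is pivotal for $0\lra(n,0)$. Lemma~\ref{lem:piv}, with all weights lowered, and Proposition~\ref{prop:cones} for $\Phi^+$ therefore show that the decay rate of $\Phi^-$ exceeds $\tau$. By~\eqref{eq:Wbound}, the weights $e^{\tau t}W(\gamma)$ of $\Phi^-$ then have exponential tails and a finite sum. By~\eqref{eq:renewal}, this sum is the geometric series generated by the mass of $p^-$.
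\end{proof}

\begin{lemma}\label{lem:kernel}
The kernel $k$, including its entries at $\ini$ and $\out$, is at most $Ce^{-ct}$ and is continuous in $J$. Furthermore,
\begin{equation}\label{eq:close}
|k(y,y';t)-p^\pm(y'-y;t)|\le Ce^{-c(t+|y|+|y'|)}\qquad\text{if }\pm y>0\text{ and }\pm y'>0 .
\end{equation}
For $\sigma=\tau$ and $y,y'\in\Y$, the kernel $k(y,y';t)$ is $C^1$ in $J$, and
\begin{equation}\label{eq:deriv}
|\partial_Jk(y,y';t)|\le Ce^{-c(t+|y|+|y'|)} .
\end{equation}
\end{lemma}

\begin{proof}
The first bound is Proposition~\ref{prop:rep}. Continuity follows from (M), which gives a uniform approximation by finite volumes.

If $|y|\le2at$, then~\eqref{eq:close} follows from the exponential tails. Otherwise, a piece of length $t$ starting at height $y$ stays at distance $|y|/2$ from $\cL$, and it has at most $Ct^2$ incident edges. By (M), its weight $W$ and all the numbers $p_k(j)$ agree with their homogeneous counterparts up to a factor $1+O(e^{-c|y|})$. The two joint laws of the ranges are then within $Ce^{-c|y|}$ in total variation. So the two values of $Q$ differ by at most $Ce^{-c|y|}$ times the homogeneous weight $W$. Summing with~\eqref{eq:Wbound} gives~\eqref{eq:close}.

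For~\eqref{eq:deriv}, let $\partial$ be the derivative with respect to $\log(e^{\beta J}-1)$. For finite $A$,
\[
\partial\log\phi(A)=\sum_{e\in\cL}\bigl[\Phi(e\text{ open}\mid A)-\Phi(e\text{ open})\bigr].
\]
This holds in finite volume and passes to the limit, since the term indexed by $e$ is $O(e^{-c\,d(e,A)})$. For a piece $\gamma$ as above, put $\varepsilon=t\,e^{-c(|y|-at)^+}$. Then $|\partial\log W(\gamma)|\le C\varepsilon$.

Next, let $A=E_k$, $D=E_{k-1}\cup\dots\cup E_{k-j}$ and $A'=E_1\cup\dots\cup E_{k-j-1}$. We have
\[
\bP(r_k\le j)=\frac{\phi(A\cup D)\,\phi(A'\cup D)}{\phi(D)\,\phi(A\cup A'\cup D)}.
\]
In the logarithmic derivative of this ratio, the four terms indexed by $e$ can be paired in two ways. By (M), their sum is at most $C\exp(-c\max\{d(e,A),d(e,A')\})$ in absolute value. Since $d(A,A')\ge j-1$, it follows that $|\partial\bP(r_k=j)|\le C\varepsilon e^{-cj}$, after decreasing $c$. By independence and Lemma~\ref{lem:cover},
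\[
|\partial\bP(\text{all covered})|\le\sum_{k,j}|\partial\bP(r_k=j)|\;\bP(\text{all covered}\mid r_k=j)\le C\varepsilon e^{-cm}.
\]
Hence $|\partial Q(\gamma)|\le C\varepsilon e^{-cm}W(\gamma)$. Summing with Proposition~\ref{prop:cones} gives~\eqref{eq:deriv}, provided $c_0$ is decreased if necessary.
\end{proof}

\section{Excursions Away from the Wall}\label{sec:exc}

\subsection{An Algebra of Excursion Measures}
It is convenient to follow the mass and the shape of long excursions at the same time. We do this with a path version of the convolution algebras of~\cite{CNW}.

A \emph{trajectory} of duration $n\ge0$ is a polygonal line from $(0,0)$ to column $n$, with specified vertices in $\Z^2$, increasing abscissae, and slopes in $[-a,a]$. Let $H$ be its largest absolute height. For $n\ge1$, let $X$ be its image under $(t,y)\mapsto(t/n,y/\sqrt n)$. We regard $X$ as a compact set, use the Hausdorff metric, and identify functions with their graphs.

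Consider families $\mu=(\mu_n)_{n\ge0}$, where $\mu_n$ is a signed measure on the trajectories of duration $n$. They are multiplied by concatenating trajectories. Write $\mu(n)$ for the total mass of $\mu_n$, and set
\[
\hat\mu=\sum_n\mu(n),\qquad|\mu|_1=\sum_n\int d|\mu_n|,\qquad\|\mu\|=\sup_n\int(1+\sqrt n+H)^3\,d|\mu_n| .
\]
Let $\cE$ be the set of $\mu$ with $\|\mu\|<\infty$ for which there is a number $\sfc(\mu)$ such that
\begin{equation}\label{eq:E}
n^{3/2}\int G(X)\,d\mu_n\longrightarrow\sfc(\mu)\,\bE\,G(\sqrt\chi\,\fre)
\end{equation}
for every bounded Lipschitz function $G$. Families with exponentially decaying total variation belong to $\cE$, with $\sfc=0$.

\begin{lemma}\label{lem:algebra}
Up to a constant factor in the norm, $\cE$ is a Banach algebra. The functional $\sfc$ is continuous, and $\sfc(\mu\nu)=\sfc(\mu)\hat\nu+\hat\mu\,\sfc(\nu)$. If $F$ is a finite matrix of nonnegative elements of $\cE$ and $\hat F$ has spectral radius less than $1$, then $\sum_jF^j$ converges in $\cE$.
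\end{lemma}

\begin{proof}
We have $|\mu|_1\le C\|\mu\|$ and $|\sfc(\mu)|\le\|\mu\|$, and~\eqref{eq:E} passes to limits in norm. The quantity $1+\sqrt n+H$ is subadditive under concatenation. Therefore
\begin{equation}\label{eq:prod}
\|\mu^1\cdots\mu^j\|\le j^2\sum_i\|\mu^i\|\prod_{l\ne i}|\mu^l|_1 .
\end{equation}
In $(\mu\nu)_n$, sum over the duration $l$ of the shorter factor. For fixed $l$, removing this factor moves $X$ by $O(l/\sqrt n)$. After multiplication by $n^{3/2}$, the corresponding term is $O((1+l)^{-3/2})$. Dominated convergence gives~\eqref{eq:E} for $\mu\nu$, with the stated constant. Finally, \eqref{eq:prod} bounds the entries of $F^j$ by $Cj^3\varrho^j$ for some $\varrho<1$.
\end{proof}

For $u,v\ge1$, let $g^+(u,v)$ be the family that gives to a trajectory its probability under the walk of Lemma~\ref{lem:bulk}, provided that, when started at height $u$, it stays at positive heights and ends at height $v$. The next lemma is proved in Section~\ref{sec:fluct}.

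\begin{lemma}\label{lem:rw}
We have $g^+(u,v)\in\cE$, $\sfc(g^+(u,v))>0$ and $\|g^+(u,v)\|\le C(uv)^3$.
\end{lemma}

\subsection{Reduction to a Scalar Renewal Process}
Regard $k(y,y')$ as the family that gives mass $k(y,y';t)$ to the segment from $(0,0)$ to $(t,y'-y)$. The states $\ini$ and $\out$ are placed at height $0$. Let
\[
\bZ=\sum_{M\ge0}\ \sum_{y_0,\dots,y_M\in\Y}k(\ini,y_0)\,k(y_0,y_1)\cdots k(y_{M-1},y_M)\,k(y_M,\out).
\]
For each duration this is a finite sum. By Proposition~\ref{prop:rep},
\begin{equation}\label{eq:Z}
e^{\sigma n}\Phi_J^{[n]}\bigl(0\lra(n,0)\bigr)=\bZ(n)+O(e^{-cn}).
\end{equation}
Fix a reference height $o\in\{0,-1\}\cap\Y$; it is $0$ unless we say otherwise. Splitting the sequence $y_0,\dots,y_M$ at its visits to $o$ gives
\begin{equation}\label{eq:split}
\bZ=\alpha_0+\alpha_L\sum_{j\ge0}f^j\,\alpha_R .
\end{equation}
Here $\alpha_0$ collects the sequences that avoid $o$. The families $\alpha_L$ and $\alpha_R$ collect the portions before the first visit and after the last one, and $f$ collects the portions between successive visits. By~\eqref{eq:pos}, $\hat\alpha_L$ and $\hat\alpha_R$ are positive.

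\begin{proposition}\label{prop:wet}
Let $\sigma=\tau$ and $\xi(J_0)=\tau$. For $J$ in a neighbourhood of $J_0$, the families $f,\alpha_0,\alpha_L,\alpha_R$ belong to $\cE$ and depend continuously on $J$, and $J\mapsto f$ is $C^1$. At $J=J_0$ we have $\sfc(f)>0$ and $\hat f\le1$.
\end{proposition}

\begin{proof}
Let $L$ be large, $A=[-L,L]\cap\Y$ and $A^c=\Y\setminus A$.

\emph{Step 1: excursions in $A^c$.} Let $k_0$ be the kernel on $A^c$ that equals $p^+$ between heights above $L$, equals $p^-$ between heights below $-L$, and vanishes otherwise. Let $g_0=\sum_jk_0^j$. Above $L$ we have $g_0(y,y')=g^+(y-L,y'-L)$. Below $-L$, its mass decays exponentially in the duration, by Lemma~\ref{lem:bulk}. So $g_0$ has entries in $\cE$, and $\|g_0(y,y')\|\le C|yy'|^3$ uniformly in $L$.

Put $V=k|_{A^c\times A^c}-k_0$. Then $\|V(y,y')\|\le Ce^{-c(|y|+|y'|)}$. For heights of the same sign this is~\eqref{eq:close}. For heights of opposite signs it holds because the step has length at least $(|y|+|y'|)/a$. For each duration we have the finite expansion
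\[
g:=\sum_j(k|_{A^c\times A^c})^j=\sum_jg_0(Vg_0)^j .
\]
The $j$th term on the right has norm at most
\[
C|yy'|^3\Bigl(C\sum_{z,z'\in A^c}|zz'|^3e^{-c(|z|+|z'|)}\Bigr)^j\le C|yy'|^3(Ce^{-cL})^j .
\]
For large $L$, it follows that $g(y,y')\in\cE$ and $\|g(y,y')\|\le C|yy'|^3$. Also $\|g(L+1,L+1)-g^+(1,1)\|\le CL^6e^{-cL}$. We fix $L$ so large that $\sfc(g(L+1,L+1))>0$.

\emph{Step 2: returns to $A$.} For $y\in A\cup\{\ini\}$ and $y'\in A\cup\{\out\}$, put
\[
F(y,y')=k(y,y')+\sum_{z,z'\in A^c}k(y,z)\,g(z,z')\,k(z',y'),
\]
with $k(\ini,\out)=0$. The series converges in $\cE$, since $\|k(y,z)\|$ and $\|k(z,y')\|$ decay exponentially in $|z|$.

By~\eqref{eq:deriv} and dominated convergence, $J\mapsto k_J-k_{J_0}$ is $C^1$ for the norm $\sum_{y,y'}(1+|y|)^3(1+|y'|)^3\|\cdot(y,y')\|$. The entries at $\ini$ and $\out$ are continuous in the analogous norm. The series above converge geometrically, uniformly in $J$. So $F$ is continuous in $J$, and its restriction $F_A$ to $A\times A$ is $C^1$.

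Take $J=J_0$. By~\eqref{eq:renewal} and~\eqref{eq:Wbound}, the masses of the entries of $\sum_jF_A^j$ are bounded in the duration. Hence $\sum_nz^nF_A(n)$ has spectral radius less than $1$ for every $z\in(0,1)$, and $\hat F_A$ has spectral radius at most $1$. The same argument gives $\hat f\le1$. By~\eqref{eq:pos}, $\hat F_A$ is irreducible. By the Perron--Frobenius theorem, its restriction to $A'=A\setminus\{o\}$ therefore has spectral radius less than $1$. This persists for $J$ near $J_0$.

By Lemma~\ref{lem:algebra}, $S=\sum_jF_{A'}^j=(1-F_{A'})^{-1}$ has entries in $\cE$. It is $C^1$ in $J$, being an inverse in a Banach algebra. The four families in~\eqref{eq:split} are
\[
F(y,y')+\sum_{z,z'\in A'}F(y,z)S(z,z')F(z',y'),\qquad y\in\{\ini,o\},\quad y'\in\{o,\out\}.
\]
This proves the first claim. Finally, by~\eqref{eq:pos}, $f$ dominates the product of a fixed ascent from $o$ to $L+1$, the family $g(L+1,L+1)$, and a fixed descent to $o$. Hence $\sfc(f)>0$.
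\end{proof}

\begin{proposition}\label{prop:dry}
Let $\sigma=\xi(J)<\tau$. Then $f(n),\alpha_0(n),\alpha_L(n),\alpha_R(n)$ decay exponentially, and $\hat f=1$.
\end{proposition}

\begin{proof}
Both kernels $p^\pm$ now have mass less than $1$. By Lemma~\ref{lem:kernel}, there are $\eta>0$ and $L$ such that $\sum_{y',t}e^{\eta t}k(y,y';t)\le1-\eta$ whenever $|y|>L$. The matrix $F$ of the previous proof therefore has an exponential moment in the duration. As before, $\hat f\le1$ and $\hat F_{A'}$ has spectral radius less than $1$. The latter property survives a small exponential tilt, so the four families have exponential moments. If $\hat f<1$, then $\bZ(n)$ decays exponentially, which contradicts~\eqref{eq:Z} and Lemma~\ref{lem:xi}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:window}}\label{sec:proofs}

We first locate the transition. We then find the asymptotics of $\bZ(n)$ and the limit of the trajectory under $\bZ_n/\bZ(n)$ in each regime. In Section~\ref{sec:back} we transfer these to the cluster in the box.

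\subsection{Location of the Transition}
We write $f_J$ for $f$ with the normalization $\sigma=\tau$.

\begin{proposition}\label{prop:Jc}
We have $\hat f_J<1$ for $J<\Jc$, and $\hat f_{\Jc}=1$. Moreover, $\Jc>1$ and $\partial_J\hat f_J>0$ at $\Jc$.
\end{proposition}

\begin{proof}
Let $\Sigma(J)=\sum_ne^{\tau n}\Phi^{[n]}_J(0\lra(n,0))$. By~\eqref{eq:Z} and~\eqref{eq:split}, wherever Proposition~\ref{prop:wet} applies,
\begin{equation}\label{eq:crit}
\Sigma(J)<\infty\iff\hat f_J<1 .
\end{equation}
If $\hat f_{\Jc}<1$, then by continuity $\Sigma(J)<\infty$ for some $J>\Jc$. This contradicts $\xi(J)<\tau$. Hence $\hat f_{\Jc}=1$.

Let $J_1<J_2$, with $J_2$ covered by Proposition~\ref{prop:wet}. Each factor $f$ in~\eqref{eq:split} begins at a cone-point of height $0$. The edge to the right of this point lies in $\cL$ and is pivotal for $0\lra(n,0)$. Lemma~\ref{lem:piv} and Proposition~\ref{prop:rep} therefore give
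\begin{equation}\label{eq:strict}
\Sigma(J_1)\le C+\hat\alpha_0+\hat\alpha_L\hat\alpha_R\sum_{j\ge0}\bigl((1-\epsilon)\hat f_{J_2}\bigr)^j,\qquad\epsilon\ge c(J_2-J_1),
\end{equation}
where the $\alpha$'s are those of $J_2$. Taking $J_2=\Jc$ shows that $\hat f_{J_1}<1$ for all $J_1<\Jc$. Now take $J_1=\Jc$, for which the left side is infinite. This shows that $\hat f_{J_2}\ge1+c(J_2-\Jc)$ for $J_2$ slightly above $\Jc$, so the derivative is positive.

It remains to exclude $\Jc=1$. Choose $J''\in(J',1)$, and consider the model with parameters $(1,J'')$ in place of $(J,J')$. Its decay rate is $\tau$, so Proposition~\ref{prop:wet} with $o=-1$ gives $\hat f\le1$ for this model. Each factor $f$ now provides a pivotal horizontal edge at height $-1$. Lowering $J''$ to $J'$ lowers the weight of all such edges. The argument for~\eqref{eq:strict} thus gives $\Sigma(1)<\infty$ in the original model. By~\eqref{eq:crit}, $\hat f_1<1$, and so $\Jc\neq1$.
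\end{proof}

\subsection{The Regimes $J<\Jc$ and $J>\Jc$}
Let $J<\Jc$. Since $\hat f<1$, Lemma~\ref{lem:algebra} and~\eqref{eq:split} show that $\bZ\in\cE$, with
\[
\sfc(\bZ)\ge\hat\alpha_L\hat\alpha_R\,\sfc(f)(1-\hat f)^{-2}>0 .
\]
By~\eqref{eq:E}, $\bZ(n)\sim\sfc(\bZ)n^{-3/2}$ and the rescaled trajectory converges to $\sqrt\chi\,\fre$.

Let $J>\Jc$ and $\sigma=\xi(J)$. By Proposition~\ref{prop:dry} and~\eqref{eq:pos}, $f(\cdot)$ is an aperiodic probability law with exponential tails. The renewal theorem gives
\[
\bZ(n)\to\hat\alpha_L\hat\alpha_R\Big/\sum_mmf(m)>0 .
\]
The terms of~\eqref{eq:split} that contain a factor of duration greater than $\ell$ have total mass at most $Cne^{-c\ell}$. Hence $H\le C\log n$ with probability tending to one.

\subsection{The Critical Point and the Critical Window}
Put $f=f_{\Jc}$, let $f'\in\cE$ be the derivative of $f_J$ at $\Jc$, and set
\[
\kappa=\frac{\widehat{f'}}{\sfc(f)\sqrt{2\pi}}>0 .
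\]
The sequence $f(\ell)\sim\sfc(f)\ell^{-3/2}$ is a probability law, and it is positive for all $\ell\ge1$ by~\eqref{eq:pos}. Let $u(m)=\sum_jf^j(m)$. Let $\bP_m$ be the law of the renewal set $\mathcal R\subset[0,m]$ with gap law $f(\cdot)$, conditioned to contain $m$. Denote its gaps by $\ell_1,\dots,\ell_M$. The following lemma is proved in Section~\ref{sec:fluct}.

\begin{lemma}\label{lem:ren}
We have $u(m)\sim(2\pi\sfc(f))^{-1}m^{-1/2}$, and $\sup_m\bE_me^{BM/\sqrt m}<\infty$ for every $B$. For every bounded function $\psi$, under $\bP_m$,
\[
\Bigl(\frac{\mathcal R}m,\ \frac1{\sqrt m}\sum_{i\le M}\psi(\ell_i)\Bigr)\Rightarrow\Bigl(\{\frb=0\},\ \frac{\sum_\ell f(\ell)\psi(\ell)}{\sfc(f)\sqrt{2\pi}}\,\sfL\Bigr).
\]
\end{lemma}

Let $J_n=\Jc+s/\sqrt n$; the critical point is the case $s=0$. In $\cE$ we have $f_{J_n}=f+sn^{-1/2}f'+o(n^{-1/2})$. The function $\psi(\ell)=f'(\ell)/f(\ell)$ is bounded, and
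\[
\prod_{i\le M}\frac{f_{J_n}(\ell_i)}{f(\ell_i)}=\exp\Bigl(\frac s{\sqrt n}\sum_{i\le M}\psi(\ell_i)+o(1)\frac M{\sqrt n}\Bigr),
\]
uniformly in the gaps. Let $u_n(m)=\sum_jf_{J_n}^j(m)$. It equals $u(m)$ times the $\bE_m$-expectation of this product. By Lemma~\ref{lem:ren}, $u_n(m)\le Cu(m)$ for $m\le n$. If $n-m$ stays bounded, then $u_n(m)\sim u(n)\bE e^{\kappa s\sfL}$. In that case the rescaled renewal set, with the weights $f_{J_n}$, converges to the zero set of $\frb$ under the density $e^{\kappa s\sfL}/\bE e^{\kappa s\sfL}$.

Now use~\eqref{eq:split}. The term $\alpha_0(n)$ is $O(n^{-3/2})$. The terms in which $\alpha_L$ and $\alpha_R$ have total duration greater than $T$ contribute at most
\[
C\sum_{T<l\le n}l^{-3/2}(1+n-l)^{-1/2}\le C(Tn)^{-1/2}+Cn^{-1}.
\]
So the durations of the two end factors are tight. With the $\alpha$'s evaluated at $\Jc$, we obtain
\begin{equation}\label{eq:Zcrit}
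\bZ(n)\sim\frac{\hat\alpha_L\hat\alpha_R}{2\pi\sfc(f)\sqrt n}\;\bE e^{\kappa s\sfL}.
\end{equation}

Given the renewal set, the portions of the trajectory over the gaps are independent. Over a gap of length $\ell$, the law of the portion is within $O(n^{-1/2})$ in total variation of $f_\ell/f(\ell)$, where $f_\ell$ is the component of $f$ of duration $\ell$. By~\eqref{eq:E}, the portions over the gaps longer than $\delta n$ converge to independent Brownian excursions. The definition of the norm gives $\bE H^3\le C\ell^{3/2}$ for each portion. So the conditional probability that some gap of length at most $\delta n$ carries a portion with $H>\epsilon\sqrt n$ is at most
\[
C\epsilon^{-3}\sum_{i:\,\ell_i\le\delta n}(\ell_i/n)^{3/2}\le C\epsilon^{-3}\sqrt\delta .
\]
The process $|\frb|$ is obtained by filling the gaps of its zero set with independent scaled excursions, and $\sfL$ is a function of this zero set~\cite{RY}. Letting $n\to\infty$ and then $\delta\to0$, we conclude that the rescaled trajectory converges to $\sqrt\chi\,|\frb|$ under the tilted law.

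To prove~\eqref{eq:order}, let $J\downarrow\Jc$, so that $\eta=\tau-\xi(J)\downarrow0$. Proposition~\ref{prop:dry} says that $\sum_mf_J(m)e^{-\eta m}=1$. The tail of $f$ and differentiability at $\Jc$ give
\[
\sum_mf_J(m)e^{-\eta m}=1-\bigl(2\sqrt\pi\,\sfc(f)+o(1)\bigr)\sqrt\eta+\bigl(\widehat{f'}+o(1)\bigr)(J-\Jc).
\]
Hence $\eta\sim\frac12\kappa^2(J-\Jc)^2$.

\subsection{Back to the Cluster in the Box}\label{sec:back}
In all the cases above, $\bZ(n)\ge cn^{-3/2}$ and $(\sigma-\xi(J))n\le C$; in the window, the second bound follows from~\eqref{eq:order}. By Proposition~\ref{prop:rep}, the cluster under $\Phi^{[n]}_J(\,\cdot\mid0\lra(n,0))$ can be coupled with the concatenation $\lambda_L\circ\lambda_1\circ\dots\circ\lambda_R$ up to an exponentially small error.

Consider the concatenations that contain a piece or an end of length greater than $\ell$. Sum over the endpoints of that part, and bound the weight on each side of it by~\eqref{eq:renewal}, \eqref{eq:Wbound} and the tails of $\rho_L,\rho_R$. Their total normalized mass is at most $Cn^4e^{-c\ell}$. So, with probability tending to one, all lengths are at most $C\log n$. By the cone condition, the cluster is then within vertical distance $C\log n$ of the trajectory in every column. Hausdorff convergence of graphs to the graph of a continuous function implies uniform convergence. Together with~\eqref{eq:Z}, this proves the analogues of Theorems~\ref{thm:main} and~\ref{thm:window} in the strip.

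Finally, let $n=2N$ and translate $v_L$ to $0$. The measure $\Phi_{J,\Lambda}$ is obtained from $\Phi^{[n]}_J$ by deleting the edges that leave $\Lambda$. By~\eqref{eq:cluster} and~\eqref{eq:mix}, the two measures give the same probability, up to a factor $1+O(e^{-cN})$, to each cluster whose heights stay in $[-N/2,N/2]$. The event that $v_L$ is connected to $v_R$ and to a vertex outside this range is increasing. Its probability in the box is therefore at most its probability in the strip, which is $o(\Phi_J^{[n]}(0\lra(n,0)))$ by the limits just proved. So the two connection probabilities are asymptotically equal, and the two conditional laws of the cluster are close in total variation. This completes the proof of both theorems.\qed

\section{Fluctuation Estimates}\label{sec:fluct}

\subsection{Proof of Lemma~\ref{lem:rw}}
The steps $(\theta,\zeta)$ have exponential tails and are symmetric in $\zeta$. By~\eqref{eq:pos}, the differences of points in their support generate $\Z^2$. Let $\mathcal A$ be the event that the walk started at $(0,u)$ hits $(n,v)$ while staying at positive heights. We use the following results of \cite[Theorems~5.1--5.3]{IOVW}, which build on~\cite{DW,DuW}.
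\begin{itemize}
\item For fixed $u,v\ge1$, the quantity $n^{3/2}\bP(\mathcal A)$ has a positive limit. Conditionally on $\mathcal A$, the rescaled trajectory converges in the uniform topology to $\sqrt\chi\,\fre$.
\item For $1\le u,v<\sqrt n$, we have $\bP(\mathcal A)\le Cuv\,n^{-3/2}$.
\end{itemize}
Only the norm bound remains to be proved. Let $h_0=5\max(\sqrt n,u,v)$. The second item, or the trivial bound $\bP(\mathcal A)\le1$, gives $h_0^3\,\bP(\mathcal A)\le C(uv)^3$.

The non-uniform local limit theorem \cite[Theorem~22.1]{BR} implies that the sum of $j$ steps equals $x$ with probability at most $Cj\,|x-j(\bE\theta,0)|^{-4}$. Summing over $j\le m$, the walk started at $0$ hits $(m,y)$ with probability at most
\begin{equation}\label{eq:green}
Cm|y|^{-3},\qquad y\ne0 .
\end{equation}

Let $h\ge h_0$, and let $H'\ge H$ be the largest height reached by the walk. A step with $|\zeta|\ge h/4$ occurs among the first $n$ steps with probability at most $Cne^{-ch}$. Suppose that there is no such step, that $\mathcal A$ occurs, and that $H'\ge h$. Cut the path at its first visit to heights at least $h$, and at its last visit to heights at least $h/4$. The latter visit is at a height below $h/2$.

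By the gambler's ruin estimate, the possible first portions have total probability at most $Cu/h$. After time reversal, the possible last portions have total probability at most $Cv/h$. Given these two portions, the middle one has prescribed endpoints whose heights differ by at least $h/2$. By~\eqref{eq:green}, it contributes at most $Cnh^{-3}$. Hence
\[
\bP(\mathcal A,\ H'\ge h)\le Cuv\,nh^{-5}.
\]
Integrating against $3h^2\,dh$ over $[h_0,\infty)$ gives at most $Cuv$. Thus $\bE[(1+\sqrt n+H)^3;\mathcal A]\le C(uv)^3$.\qed

\subsection{Proof of Lemma~\ref{lem:ren}}
For a gap law with $f(\ell)\sim\sfc(f)\ell^{-3/2}$, the asymptotics of $u(m)$ are \cite[Theorem~B]{Don}. The convergence of $\mathcal R/m$ to $\{\frb=0\}$, in the Hausdorff metric, is \cite[Proposition~5.2]{CGZ}; see also~\cite{DGZ}.

Let $\bP$ be the law of the unconditioned process. If $i$ is the last point of $\mathcal R\cap[0,m/2]$, the density of this set under $\bP_m$ with respect to $\bP$ is
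\[
\frac{\sum_{m/2<j\le m}f(j-i)\,u(m-j)}{u(m)\sum_{j>m/2}f(j-i)} .
\]
Splitting the numerator at $j=3m/4$ shows that this is bounded. By reversal, the same holds for the second half of $\mathcal R$. It therefore suffices to prove the estimates below under $\bP$, for the gaps contained in $[0,m/2]$. The one gap that straddles $m/2$ affects none of them.

For $0<y\le m$, Markov's inequality gives
\[
\bP(M\ge j)\le e^y\bigl(\bE e^{-y\ell_1/m}\bigr)^j\le e^{y-cj\sqrt{y/m}}.
\]
Taking $y$ large gives the exponential moments, and the two halves are combined by the Cauchy--Schwarz inequality. In particular, $M/\sqrt m$ is tight.

Apply Kolmogorov's maximal inequality to the first $B\sqrt m$ gaps, with $B$ large. It shows that
\[
\frac1{\sqrt m}\sum_{i\le M}\psi(\ell_i)-\frac M{\sqrt m}\sum_\ell f(\ell)\psi(\ell)\to0
\]
in probability. Since $\bP(\ell_1>\delta m)\sim2\sfc(f)(\delta m)^{-1/2}$, it also shows that
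\[
\sqrt\delta\;\#\{i\le M:\ell_i>\delta m\}-2\sfc(f)\frac M{\sqrt m}\to0
\]
in probability, as $m\to\infty$ and then $\delta\to0$. By L\'evy's theorem~\cite{RY}, $\sqrt\delta$ times the number of gaps of $\{\frb=0\}$ longer than $\delta$ converges almost surely to $\sqrt{2/\pi}\,\sfL$. Hence $M/\sqrt m$ converges to $\sfL/(\sfc(f)\sqrt{2\pi})$, jointly with $\mathcal R/m$.\qed

\appendix
\section{A Coupling Inequality}

The following is Lemma~3.1 of~\cite{IOVW}, stated for a general set of modified edges. We include a short proof based on the same coupling.

\begin{lemma}\label{lem:piv}
Let $x'\le x$ be edge weights on a finite graph, with free measures $\Phi_{x'}$ and $\Phi_x$. Suppose that $x'_e\le(1-\delta)x_e$ and $x_e\le x_{\max}$ for all $e$ in a set $S$. Put $\epsilon=\delta/(1+x_{\max})$. Then, for every increasing event $A$,
\[
\Phi_{x'}(A)\le\Phi_x\bigl[\mathbf 1_A\,(1-\epsilon)^{\#\{e\in S:\ e\text{ is pivotal for }A\}}\bigr].
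\]
For connection events, the inequality extends to our strip measures.
\end{lemma}

\begin{proof}
Order the edges. Let $\pi_i(\cdot)$ and $\pi'_i(\cdot)$ be the conditional probabilities that $e_i$ is open given the earlier edges, under $\Phi_x$ and $\Phi_{x'}$. Take independent uniform variables $U_i$, and set $\omega_{e_i}=\mathbf 1\{U_i<\pi_i(\omega)\}$ and $\omega'_{e_i}=\mathbf 1\{U_i<\pi'_i(\omega')\}$. Then $\omega\sim\Phi_x$, $\omega'\sim\Phi_{x'}$ and $\omega'\le\omega$.

Let $e_i\in S$. Lowering its own weight multiplies its odds of being open by at most $1-\delta$, and lowering the other weights can only reduce them further. Since $1-\pi_i\ge1/(1+x_{\max})$, this gives $\pi'_i(\omega')\le\pi'_i(\omega)\le(1-\epsilon)\pi_i(\omega)$.

If $\omega'\in A$, then $\omega\in A$, and every edge that is pivotal in $\omega$ is open in both configurations. Given $\omega$, the variables $U_i$ of its open edges are independent and uniform on $[0,\pi_i(\omega))$. Each pivotal edge in $S$ thus costs a factor $1-\epsilon$.

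For a connection event, the functions on both sides depend only on one cluster, which is almost surely finite. We may therefore pass to infinite volume.
\end{proof}

\end{document}
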